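# Perfect powers in elliptic divisibility sequences generated by a non-integral point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Everest, Reynolds and Stevens asked whether an elliptic divisibility sequence contains only finitely many perfect powers. We prove that it does whenever the generating point is non-integral. Over $\mathbb Q$ this was known only under restrictions on the curve and the point, or assuming either the $abc$ conjecture or conjectures from the Langlands programme. Our proof is unconditional, works over every number field, and bounds the prime exponents effectively.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve given by an integral Weierstrass equation of discriminant $\Delta$, and let $P\in E(\mathbb Q)$ have infinite order. Write $x(nP)=A_n/B_n^2$ in lowest terms, with $B_n\ge1$. Then $(B_n)_{n\ge1}$ is the *elliptic divisibility sequence* generated by $P$. The point is *non-integral* if $B_1>1$. In 2007, Everest, Reynolds and Stevens [ERS] asked whether $(B_n)$ contains only finitely many perfect powers.

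### Previous results

- Everest, Reynolds and Stevens proved finiteness for each fixed exponent. They also observed that the $abc$ conjecture gives finiteness with the exponent varying.
- Reynolds [R] proved finiteness when $B_1$ is divisible by $2$ or $3$, and for non-integral points on $y^2=x^3+d$.
- Alfaraj [A] proved it for non-integral points on $y^2=x(x^2+b)$ with $b>0$.
- Nowroozi and Siksek [NS] proved it when $P$ is non-integral, $\Delta>0$, and $P$ lies on the identity component of $E(\mathbb R)$. They obtained it for all non-integral points assuming three conjectures over number fields: Serre's modularity conjecture, Serre's uniformity conjecture, and the Ramanujan–Petersson conjecture.

To my knowledge these are the best results with varying exponent; see also the recent account in [B]. Perfect powers in products of terms are studied, for a fixed exponent, in [HLS] and [B].

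### New results

**Theorem 1.** *Let $E/\mathbb Q$ be any elliptic curve given by an integral Weierstrass equation, and let $P\in E(\mathbb Q)$ be any non-integral point of infinite order. Then $(B_n)$ contains only finitely many perfect powers.*

This is the conditional theorem of [NS] with all three conjectures removed. For example, it applies to $P=(11/49,\,20/343)$ on $y^2+y=x^3+x^2$. Here $B_1=7$, $\Delta=-43$ and $j=-2^{12}/43$, so none of the unconditional theorems of [R], [A], [NS] applies.

We prove more. From now on $K$ is any number field, $E/K$ is given by a Weierstrass equation over $\mathcal O_K$ of discriminant $\Delta$, and $P\in E(K)$ is any point of infinite order, integral or not. Let $\mathfrak B_n^2$ be the denominator ideal of $x(nP)$. The letter $\ell$ always denotes a prime number. For a finite set $S$ of prime ideals, a non-zero ideal or element is an *$\ell$-th power outside $S$* if its valuation at every prime not in $S$ is divisible by $\ell$.

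**Theorem 2.** *Each of the following conditions holds for only finitely many pairs $(n,\ell)$, and in each case $\ell$ is bounded by an effectively computable constant.*

*(a) $\mathfrak B_n=\mathfrak c\,\mathfrak a^\ell$ for some integral ideal $\mathfrak a$. Here $\mathfrak c$ is a fixed non-zero integral ideal that is not a term of the sequence.*

*(b) $m\mid n$ and $\mathfrak B_n$ is an $\ell$-th power outside $S$. Here $m$ and $S$ are fixed, and $\mathfrak B_m$ has a prime factor outside $S$.*

*(c) $\mathfrak B_n\mathfrak B_{n+1}\cdots\mathfrak B_{n+k-1}$ is the $\ell$-th power of an ideal. Here $k$ is fixed and $\mathfrak B_1\cdots\mathfrak B_k\ne(1)$.*

Theorem 1 is part (b) with $K=\mathbb Q$, $m=1$ and $S=\emptyset$. The hypothesis in (a) says exactly that there is no trivial solution $\mathfrak a=(1)$. All three parts follow from the next theorem.

**Theorem 3.** *Let $q$ be a prime number and $S$ a finite set of primes of $K$. There are effectively computable integers $a$ and $\ell_0$, depending only on $K,E,P,q,S$, with the following property. If $q^a\mid n$ and $\ell>\ell_0$, then $\mathfrak B_n$ is not an $\ell$-th power outside $S$.*

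We do not settle the question of [ERS] for integral points. When $B_1=1$, Theorem 2(b) treats the multiples of any fixed $m$ with $B_m>1$, but prime indices, for instance, remain open. Also, the bound for $n$ in Theorem 2 is ineffective, because it uses Faltings' theorem.

### Method and credit

The starting point is Michaud-Jacobs' treatment of $x^2+y^{2\ell}=z^{3p}$ [MJ], which combines two steps. First, $y^\ell$ is factored over a real cyclotomic field into coprime $\ell$-th powers, giving ternary equations $u+v+w=0$. Second, a fixed prime, namely $3$, is known to divide $y$. This forced prime excludes the obstructing trivial solutions and bounds $\ell$.

We keep both steps. The numbers $\zeta_p^j+\zeta_p^{-j}$ are replaced by $x$-coordinates of torsion points, and $3$ is replaced by a prime factor of $B_1$.

In [MJ], as in [R], [A] and [NS], the exponent is then bounded using a Frey curve. This needs modularity and level lowering, which is why those arguments work over totally real fields. Our new step is to use the forced prime to produce many solutions from one:

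1. One forced prime forces any prescribed number $t$ of further primes. This propagation is used in [A, Lemma 3.4] and [NS, §2].
2. Each further prime divides $n$ at least $\ell/2$ times. The divisors of $n$ then give at least $(\ell/4)^t$ solutions of ternary equations, over a field and with a set of bad primes that do not depend on $t$.
3. These equations have at most $O_t(\ell^{C})$ solutions in the relevant range of heights, with $C$ independent of $t$. Taking $t>C$ bounds $\ell$.

Step 3 rests on a version of Mumford's gap principle [M] that is uniform in $\ell$. It was suggested by the work of Yu, Yuan and Zhou [YYZ], whose bound for the number of rational points on a curve of genus $g$ is polynomial in $g$ when the rank is $O(g)$. We prove what we need directly and do not use their theorem.

Throughout, $h$ is the absolute logarithmic Weil height.

## 2. Valuations and descent

Let $L/K$ be a finite extension and $\mathfrak P$ a prime of $L$ of residue characteristic $p$. For $Q\in E(L)\setminus\{O\}$ put
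$$\delta_{\mathfrak P}(Q)=\max\{0,-\tfrac12\operatorname{ord}_{\mathfrak P}x(Q)\}.$$
If $\mathfrak P$ lies over the prime $\mathfrak p$ of $K$, then $\delta_{\mathfrak P}(nP)=e(\mathfrak P/\mathfrak p)\operatorname{ord}_{\mathfrak p}\mathfrak B_n$.

We recall some facts about the formal group [Si, Chapter IV and §VII.2]. They hold for any integral Weierstrass equation. For $j\ge1$, the points with $\delta_{\mathfrak P}\ge j$, together with $O$, form an open subgroup of the compact group $E(L_{\mathfrak P})$. If $\delta_{\mathfrak P}(Q)>0$ and $p\nmid k$, then $kQ\neq O$ and $\delta_{\mathfrak P}(kQ)=\delta_{\mathfrak P}(Q)$. If $\delta_{\mathfrak P}(Q)>0$ and $p$ is odd and unramified in $L$, the formal logarithm gives $\delta_{\mathfrak P}(kQ)=\delta_{\mathfrak P}(Q)+\operatorname{ord}_pk$ for all $k\ge 1$. These facts give the following standard lemma.

**Lemma 4.** *Let $\mathfrak p$ be a prime of $K$ above $p$.*

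*(i) For each non-zero integral ideal $\mathfrak c$ there is an integer $r(\mathfrak c)\ge1$ such that $\mathfrak c\mid\mathfrak B_n$ if and only if $r(\mathfrak c)\mid n$. In particular, $\mathfrak B_m\mid\mathfrak B_n$ when $m\mid n$.*

*(ii) If $\mathfrak p\mid\mathfrak B_m$ and $p\nmid k$, then $\operatorname{ord}_{\mathfrak p}\mathfrak B_{mk}=\operatorname{ord}_{\mathfrak p}\mathfrak B_m$.*

*(iii) If $\mathfrak p\mid\mathfrak B_m$ and $p$ is odd and unramified in $K$, then $\operatorname{ord}_{\mathfrak p}\mathfrak B_{mk}=\operatorname{ord}_{\mathfrak p}\mathfrak B_m+\operatorname{ord}_pk$.*

The next lemma is the elliptic analogue of the cyclotomic factorisation in [MJ, §3].

**Lemma 5.** *Let $q$ be a prime number with $E[q]\subset E(L)$, and let $\mathfrak P\nmid q\Delta$. Let $Q\in E(L)$ have infinite order, and suppose that $\delta_{\mathfrak P}(Q)>0$ or $\ell\mid\delta_{\mathfrak P}(qQ)$. Then for every $T\in E[q]\setminus\{O\}$,*
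$$\operatorname{ord}_{\mathfrak P}\big(x(Q)-x(T)\big)\equiv-2\delta_{\mathfrak P}(Q)\pmod\ell .$$
*In particular, this residue class does not depend on $T$.*

*Proof.* Write $\delta=\delta_{\mathfrak P}$. The formal group has no $q$-torsion, so $\delta(T)=0$. The Weierstrass model is smooth over the local ring at $\mathfrak P$. The function $x-x(T)$ restricts to a non-zero rational function on the special fibre, so its divisor on the model is $(T)+(-T)-2(O)$. Intersecting with the section $Q$ gives
$$\operatorname{ord}_{\mathfrak P}\big(x(Q)-x(T)\big)=\delta(Q-T)+\delta(Q+T)-2\delta(Q).$$

Suppose that $\delta(Q\mp T)>0$. Then $Q$ and $\pm T$ have the same reduction, so $\delta(Q)=0$. Since $\mathfrak P\nmid q$, we have $\delta(Q\mp T)=\delta(q(Q\mp T))=\delta(qQ)$, which is divisible by $\ell$ by hypothesis. Thus $\delta(Q-T)$ and $\delta(Q+T)$ are always divisible by $\ell$. ∎

## 3. A gap principle uniform in the exponent

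Let $\ell\ge7$, and let $C$ be the smooth affine curve
$$X^\ell+Y^2=1$$
over $\overline{\mathbb Q}$. Its smooth completion has one further point $\infty$, where $X$ and $Y$ have poles of orders $2$ and $\ell$. Let $J$ be its Jacobian. For $Z=(X,Y)$ write $\bar Z=(X,-Y)$. Then $[\bar Z-\infty]=-[Z-\infty]$ in $J$.

**Proposition 6.** *Let $H\ge\ell$. Let $Z_j=(X_j,Y_j)\in C(\overline{\mathbb Q})$, for $1\le j\le N$, have distinct $X$-coordinates and satisfy $H\le h(Y_j)\le2H$. If $\sum_jn_j[Z_j-\infty]=0$ in $J$ with $n_j\in\mathbb Z$, then*
$$\max_j|n_j|\le\frac{14}{\ell}\sum_j|n_j|.$$

*Proof.* Replacing $Z_j$ by $\bar Z_j$ where necessary, we may assume that all $n_j\ge0$. We may also assume that $M=\sum n_j$ is positive. Fix $i$ with $n_i>0$.

There is a function $F=F_0(X)+F_1(X)Y$, with $F_0,F_1$ polynomials, whose divisor is $\sum n_j(Z_j)-M(\infty)$. The pole orders of the two summands have different parities, so
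$$2\deg F_0\le M,\qquad 2\deg F_1+\ell\le M. \tag{1}$$
Put $\bar F=F_0-F_1Y$. Comparing divisors, we may scale $F$ so that
$$F\bar F=\prod_j(X-X_j)^{n_j}. \tag{2}$$
The $X_j$ are distinct and $Y_i\ne0$, so $\bar Z_i$ is not one of the $Z_j$. Hence $F(\bar Z_i)\ne0$. We shall apply the product formula to this number.

Work over a number field $K'$ containing all the coordinates and the coefficients of $F$. For a place $v$ of $K'$, let $|\cdot|=|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put
$$m_v=\prod_j\max(1,|X_j|)^{n_j/2}.$$

**Step 1: the size of $F$ at a finite place.** Let $\|F\|$ be the largest absolute value of a coefficient of $F_0$ or $F_1$. The polynomial $Y^2-(1-X^\ell)$ is irreducible over every field, because $1-X^\ell$ has odd degree. So the coordinate ring of the reduction of $C$ at $v$ is a domain, even when $v\mid2\ell$. As in Gauss's lemma, $\|\cdot\|$ is therefore multiplicative.

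Since $\|\bar F\|=\|F\|$, equation (2) gives $\|F\|=m_v$. On $C$ we have $|Y|\le\max(1,|X|)^{\ell/2}$, so (1) gives
$$|F(X,Y)|\le m_v\max(1,|X|)^{M/2}. \tag{3}$$

**Step 2: the size of $F$ at an infinite place.** We claim that on $C(\mathbb C)$,
$$|F(X,Y)|\le8^Mm_v\max(1,|X|)^{M/2}. \tag{4}$$
The points with $|X|\ge1$ are parametrised by
$$\pi(z)=\Big(z^{-2},\ \sqrt{-1}\,z^{-\ell}\sqrt{1-z^{2\ell}}\Big),\qquad0<|z|\le1,$$
using the principal square root. Replacing $z$ by $-z$ changes the sign of $Y$. By (1), the function $G(z)=z^MF(\pi(z))$ is holomorphic on the open unit disc and continuous on its closure. By (2),
$$G(z)G(-z)=\pm\prod_j(1-X_jz^2)^{n_j}.$$
Jensen's formula now shows that the mean of $\log|G|$ on the unit circle is $\log m_v$.

Let $\mu=\max_{|z|=1}|G(z)|$. This is also the maximum of $|F|$ on $\{|X|=1\}$. Applying the maximum principle to $F$ on the compact set $\{|X|\le1\}\subset C(\mathbb C)$, and to $G$ on the disc, gives
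$$|F(X,Y)|\le\mu\max(1,|X|)^{M/2}\quad\text{on }C(\mathbb C).$$
It remains to show that $\mu\le8^Mm_v$.

By the maximum principle on $\{|X|\le4\}$, there is a point with $|X|=4$ at which $|F|\ge\mu$. So there is $z_0$ with $|z_0|=1/2$ and $|G(z_0)|\ge2^{-M}\mu$. The function $\log|G/\mu|$ is subharmonic and non-positive, and the Poisson kernel at $z_0$ is at least $1/3$. Therefore
$$-M\log2\le\log|G(z_0)/\mu|\le\frac13\int_0^{2\pi}\log\big|G(e^{\sqrt{-1}\theta})/\mu\big|\,\frac{d\theta}{2\pi}=\frac13\log\frac{m_v}{\mu}.$$
This gives $\mu\le 8^Mm_v$ and proves (4).

**Step 3: a saving when $Y_i$ is small.** Put $(c_v,\rho_v)=(1,|\ell|_v)$ for finite $v$, and $(c_v,\rho_v)=(16,1/4)$ for infinite $v$. We claim that
$$|F(\bar Z_i)|\le c_v^M\,m_v\,\max(1,|X_i|)^{M/2}\,\min(1,|Y_i|/\rho_v)^{n_i}. \tag{5}$$
If $|Y_i|\ge\rho_v$, this follows from (3) and (4).

Suppose that $|Y_i|<\rho_v$. Define $\xi(Y)=\zeta\,(1-Y^2)^{1/\ell}$ by the binomial series, where $\zeta^\ell=1$ is chosen so that $\xi(Y_i)=X_i$. Convergence is checked below. The function $\varphi(Y)=F(\xi(Y),Y)$ vanishes to order at least $n_i$ at $Y_i$. Since $\xi$ is even, $\varphi(-Y_i)=F(\bar Z_i)$.

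Let $v$ be finite. The numbers $\ell^{2k}\binom{1/\ell}{k}$ are $v$-integral. Indeed, $\binom{1/\ell}{k}\in\mathbb Z_p$ for $p\ne\ell$, and its $\ell$-adic valuation is $-k-\operatorname{ord}_\ell k!\ge-2k$. So $\xi(\ell w)$ is a power series in $w$ with integral coefficients, and converges for $|w|<1$. The coefficients of $\varphi(\ell w)$ then have absolute value at most $\|F\|=m_v$. This remains true after re-expanding about $w_i=Y_i/\ell$, because $|w_i|<1$. Hence
$$|\varphi(-Y_i)|\le m_v|2w_i|^{n_i}\le m_v(|Y_i|/\rho_v)^{n_i}.$$

Let $v$ be infinite. On $|Y|<1$ the function $\xi$ is holomorphic and $|\xi|\le2$, so $|\varphi|\le16^Mm_v$ by (4). Near the unit circle we have $|Y-Y_i|\ge1/2$. The maximum principle for $\varphi(Y)/(Y-Y_i)^{n_i}$ gives
$$|\varphi(-Y_i)|\le16^Mm_v\,(4|Y_i|)^{n_i}.$$
This proves (5).

**Step 4: the product formula.** Since $\rho_v\le1$, we have $\min(1,|Y_i|/\rho_v)\le\min(1,|Y_i|)/\rho_v$. Take logarithms in (5) and sum over $v$ with weights $[K'_v:\mathbb Q_v]/[K':\mathbb Q]$. The left side sums to $0$, the terms $\log\min(1,|Y_i|)$ sum to $-h(Y_i)$, and the terms $-\log\rho_v$ sum to $\log(4\ell)$. Thus
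$$n_i\big(h(Y_i)-\log(4\ell)\big)\le M\log16+\frac12\sum_jn_jh(X_j)+\frac M2h(X_i).$$
Now $\ell\,h(X_j)=h(1-Y_j^2)\le4H+\log2$. Since $\ell\ge7$, we also have $\log(4\ell)\le\ell/2\le H/2$ and $\log16+(\log2)/\ell<3$. Hence
$$\frac{n_iH}{2}\le M\Big(3+\frac{4H}{\ell}\Big)\le\frac{7MH}{\ell},$$
so $n_i\le14M/\ell$. ∎

**Corollary 7.** *Let $Z_1,\dots,Z_N$ be as in Proposition 6. Suppose that the classes $[Z_j-\infty]$ generate a group of rank at most $r$, where $r$ is an integer with $1\le r<\ell^2/784$. Then $N<2r$.*

*Proof.* We use the familiar fact that a small perturbation of the identity matrix has large rank (compare [Al]).

Suppose that $N\ge2r$. Discarding points, we may assume that $N=2r$. Let $\mathcal R\subset\mathbb R^N$ be the real span of the integer relations among the classes. Then $\dim\mathcal R\ge r$. Put $\varepsilon=14/\ell$. By Proposition 6, homogeneity and density, $|w_i|\le\varepsilon\|w\|_1$ for all $w\in\mathcal R$ and all $i$.

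By the Hahn–Banach theorem, the functional $w\mapsto w_i$ on $\mathcal R$ extends to a functional $w\mapsto\sum_j\Phi_{ij}w_j$ on $\mathbb R^N$ with all $|\Phi_{ij}|\le\varepsilon$. The matrix $\Phi$ fixes $\mathcal R$ pointwise. Computing its Hilbert–Schmidt norm in an orthonormal basis that extends one of $\mathcal R$, we get
$$r\le\dim\mathcal R\le\sum_{i,j}\Phi_{ij}^2\le N^2\varepsilon^2=\frac{784\,r^2}{\ell^2}.$$
This contradicts $r<\ell^2/784$. ∎

## 4. Counting solutions of ternary equations

Fix a number field $L$ and a finite set $\Sigma$ of prime ideals of $L$. Let $s$ be $|\Sigma|$ plus the number of infinite places of $L$. Let $L(\Sigma,\ell)\subset L^\times/L^{\times\ell}$ be the group of classes of elements that are $\ell$-th powers outside $\Sigma$. The exact sequence
$$1\to\mathcal O_{L,\Sigma}^\times/\mathcal O_{L,\Sigma}^{\times\ell}\to L(\Sigma,\ell)\to\operatorname{Cl}(\mathcal O_{L,\Sigma})[\ell]\to1$$
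and the unit theorem give, for every prime $\ell$,
$$|L(\Sigma,\ell)|\le|\operatorname{Cl}(L)|\,\ell^s. \tag{6}$$

**Lemma 8.** *There is an effectively computable $c=c(L,\Sigma)>0$ with the following property. Let $\ell\ge7$, and let $\gamma\in L^\times$ be an $\ell$-th power outside $\Sigma$. Then the Jacobian $J_\gamma$ of the curve $\gamma X^\ell+Y^2=1$ satisfies*
$$\operatorname{rank}J_\gamma(L)\le c\,\ell\log\ell .$$

*Proof.* Let $\mathcal T$ consist of $2$, $\ell$, the rational primes below $\Sigma$, and those ramified in $L$. Write
$$L[X]/(\gamma X^\ell-1)=\prod_jL_j$$
as a product of fields. Let $\mathcal T_j$ be the set of primes of $L_j$ above $\mathcal T$. Put $D_j=[L_j:\mathbb Q]$, so that $\sum_j D_j=\ell\,[L:\mathbb Q]$.

At a prime of $L$ not above $\mathcal T$, we can rescale $X$ to make $\gamma$ a unit. Hence the curve has good reduction there, and each $L_j/\mathbb Q$ is unramified outside $\mathcal T$.

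We use the standard $2$-descent for a hyperelliptic curve $Y^2=f(X)$ with $f$ of odd degree ([Sc]; [St, §4]). It embeds the Mordell–Weil group modulo $2$ into $\mathcal A^\times/\mathcal A^{\times2}$, where $\mathcal A=L[X]/(f)$. Elements of the image have even valuation above every odd prime of good reduction. Thus
$$J_\gamma(L)/2J_\gamma(L)\hookrightarrow\prod_jL_j(\mathcal T_j,2).$$
Applying (6) to each $L_j$, with exponent $2$, gives
$$\operatorname{rank}J_\gamma(L)\le\sum_j\Big((|\mathcal T|+1)D_j+\log_2|\operatorname{Cl}(L_j)|\Big). \tag{7}$$

Let $d_j$ be the absolute value of the discriminant of $L_j$. By Minkowski's theorem, every ideal class contains an integral ideal of norm at most $d_j^{1/2}$. The number of such ideals is at most $d_j\zeta_{L_j}(2)\le d_j\zeta(2)^{D_j}$. So $|\operatorname{Cl}(L_j)|\le2^{D_j}d_j$.

At a prime above $p$ with ramification index $e$, the exponent of the different is at most $e-1+e\operatorname{ord}_pe$. Hence $d_j\le\prod_{p\in\mathcal T}(pD_j)^{D_j}$.

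The set $\mathcal T$ is a fixed set together with $\ell$, and $D_j\le\ell\,[L:\mathbb Q]$. Therefore $\log|\operatorname{Cl}(L_j)|\ll D_j\log\ell$, with an effective constant depending only on $L$ and $\Sigma$. The lemma follows from (7). ∎

**Proposition 9.** *There is an effectively computable $\ell_1=\ell_1(L,\Sigma)$ with the following property. For all $\ell\ge\ell_1$ and $H\ge\ell$, there are at most $\ell^{s+2}$ elements $Y\in L$ such that $H\le h(Y)\le2H$ and $1-Y^2$ is an $\ell$-th power outside $\Sigma$.*

*Proof.* Put $r=\lceil c\,\ell\log\ell\rceil$. Choose $\ell_1\ge7$ so that $r<\ell^2/784$ and $4r|\operatorname{Cl}(L)|\le\ell^2$ for all $\ell\ge\ell_1$.

Fix a representative $\gamma$ of a class in $L(\Sigma,\ell)$, and fix a root $\gamma^{1/\ell}$. For each $Y$ being counted with $1-Y^2$ in this class, choose $X\in L$ with $\gamma X^\ell=1-Y^2$. Then $Z=(\gamma^{1/\ell}X,Y)$ lies on $C$.

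The classes $[Z-\infty]$ lie in a subgroup of $J(\overline{\mathbb Q})$ isomorphic to $J_\gamma(L)$, which has rank at most $r$ by Lemma 8. Distinct values of $Y^2$ give distinct first coordinates. By Corollary 7 there are fewer than $2r$ values of $Y^2$, hence fewer than $4r$ values of $Y$.

Summing over the classes and using (6) gives at most $4r|\operatorname{Cl}(L)|\,\ell^s\le\ell^{s+2}$ elements. ∎

## 5. Proof of Theorem 3

**Choice of constants.** The order of the choices matters: the field $L$ and the set $\Sigma$ are fixed before the auxiliary primes.

Let $L=K(E[q])$. The non-zero $q$-torsion points have three distinct $x$-coordinates if $q=2$, and $(q^2-1)/2\ge4$ otherwise. Choose three distinct ones, $\alpha_1,\alpha_2,\alpha_3$. Let $\Sigma$ consist of the primes of $L$ that lie above $S$, that divide $2q\Delta$, or at which some $\alpha_i-\alpha_j$ with $i\ne j$ is not a unit. Let $s$ and $\ell_1$ be as in Section 4, and put
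$$t=s+4.$$

By Siegel's theorem, for any finite set $S'$ of primes, only finitely many points of $E(K)$ have $S'$-integral $x$-coordinate [Si, §IX.3]. So infinitely many primes divide some term of the chain $\mathfrak B_q\mid\mathfrak B_{q^2}\mid\cdots$. A finite search therefore yields an integer $b\ge 1$ and primes
$$\mathfrak p_1,\dots,\mathfrak p_t\notin S$$
dividing $\mathfrak B_{q^b}$, whose residue characteristics $p_1,\dots,p_t$ are distinct, odd, different from $q$, and unramified in $K$. Put $\Pi=p_1\cdots p_t$. Choose $a\ge b$ such that
$$a>\operatorname{ord}_qr(\mathfrak p)\quad\text{for every prime }\mathfrak p\text{ of }K\text{ dividing }\Pi. \tag{8}$$

Now suppose that $q^a\mid n$ and that $\mathfrak B_n$ is an $\ell$-th power outside $S$. We must bound $\ell$. Below, "$\ell$ large" means larger than an effectively computable constant depending only on the choices just made, and not on $n$.

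**Step 1: the index has many divisors.** Each $\mathfrak p_i$ divides $\mathfrak B_n$ and is not in $S$. By Lemma 4(iii),
$$\ell\le\operatorname{ord}_{\mathfrak p_i}\mathfrak B_n=\operatorname{ord}_{\mathfrak p_i}\mathfrak B_{q^b}+\operatorname{ord}_{p_i}n.$$
For $\ell$ large it follows that $\operatorname{ord}_{p_i}n\ge\ell/2$ for all $i$. Put
$$f=\lfloor\ell/4\rfloor,\qquad d_0=\frac{n}{q\Pi^f},\qquad\mathcal D=\Big\{\frac{n}{qk}:k\ge1,\ k\mid\Pi^f\Big\}.$$
Then $\mathcal D$ is a set of integers, and
$$|\mathcal D|=(f+1)^t\ge(\ell/4)^t,\qquad d_0\ge\Pi^f,\qquad\mathcal D\subset[d_0,\Pi^fd_0]. \tag{9}$$

**Step 2: each of these divisors inherits a power condition.** We claim that for every $d\in\mathcal D$ and every prime $\mathfrak p\notin S$ of $K$,
$$\mathfrak p\mid\mathfrak B_d\quad\text{or}\quad\ell\mid\operatorname{ord}_{\mathfrak p}\mathfrak B_{qd}. \tag{10}$$
The claim includes the primes dividing $\Pi$, so these need not be added to $\Sigma$.

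To prove it, we may assume that $\mathfrak p\nmid\mathfrak B_d$ and $\mathfrak p\mid\mathfrak B_{qd}$. Then $r(\mathfrak p)$ divides $qd$ but not $d$. Hence
$$\operatorname{ord}_qr(\mathfrak p)=\operatorname{ord}_q(qd)=\operatorname{ord}_qn\ge a.$$
By (8), $\mathfrak p\nmid\Pi$. Since $n/(qd)$ divides $\Pi^f$, Lemma 4(ii) gives $\operatorname{ord}_{\mathfrak p}\mathfrak B_{qd}=\operatorname{ord}_{\mathfrak p}\mathfrak B_n$, which is divisible by $\ell$. This proves (10).

**Step 3: the ternary equations.** For $d\in\mathcal D$ put $x_d=x(dP)$ and
$$U=(\alpha_2-\alpha_3)(x_d-\alpha_1),\quad V=(\alpha_3-\alpha_1)(x_d-\alpha_2),\quad W=(\alpha_1-\alpha_2)(x_d-\alpha_3).$$
These are non-zero elements of $L$ with $U+V+W=0$.

By (10), Lemma 5 applies to $Q=dP$ at every $\mathfrak P\notin\Sigma$. So the valuations of $U$, $V$ and $W$ at such a prime are congruent modulo $\ell$. Put $Y_d=(U-V)/W$. Then
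$$1-Y_d^2=\frac{4UV}{W^2}$$
is an $\ell$-th power outside $\Sigma$.

The element $Y_d$ is the image of $x_d$ under a fixed fractional linear map. This map is non-constant, since it sends $\alpha_1$ to $1$ and $\alpha_2$ to $-1$. The $x_d$ are distinct because $P$ has infinite order. Hence the $Y_d$ are distinct.

**Step 4: counting.** A fixed invertible fractional linear map changes heights by a bounded amount. By the theory of the canonical height [Si, §VIII.9], there are therefore effectively computable constants $\eta>0$ and $c'>0$, independent of $n$, $\ell$ and $d$, such that
$$|h(Y_d)-\eta d^2|\le c'.$$
Put $H_0=\eta d_0^2/2$. By (9), $d_0\ge3^{\lfloor\ell/4\rfloor}$, so $H_0\ge\max(\ell,c')$ for $\ell$ large. Then for all $d\in\mathcal D$,
$$H_0\le h(Y_d)\le3\Pi^{2f}H_0\le\Pi^\ell H_0.$$
This range is covered by at most $\lceil\ell\log_2\Pi\rceil\le\ell\Pi$ intervals $[H,2H]$ with $H\ge\ell$. For $\ell\ge\ell_1$, Proposition 9 and (9) give
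$$(\ell/4)^{s+4}\le|\mathcal D|\le\Pi\,\ell^{s+3}.$$
Hence $\ell\le4^{s+4}\Pi$. So $\ell$ is effectively bounded in all cases, which proves Theorem 3. ∎

## 6. Proof of Theorems 1 and 2

We first treat a fixed exponent. Over $\mathbb Q$ the next lemma is due to Everest, Reynolds and Stevens [ERS]; see also [B]. We include a proof over number fields.

**Lemma 10.** *For fixed $\ell$ and $S$, only finitely many $\mathfrak B_n$ are $\ell$-th powers outside $S$.*

*Proof.* Choose a point $R$ with $5R=P$, and let $L=K(E[5],R)$. Let $\Sigma$ consist of the primes of $L$ above $S$ or dividing $5\Delta$. Choose six distinct $x$-coordinates $\beta_1,\dots,\beta_6$ of non-zero $5$-torsion points, and put
$$g(X)=\frac{(X-\beta_1)(X-\beta_2)(X-\beta_3)}{(X-\beta_4)(X-\beta_5)(X-\beta_6)}.$$

Suppose that $\mathfrak B_n$ is an $\ell$-th power outside $S$. Lemma 5, with $q=5$ and $Q=nR$, shows that $g(x(nR))$ is an $\ell$-th power outside $\Sigma$. By (6), $x(nR)$ is therefore the $X$-coordinate of an $L$-point on one of finitely many curves $\gamma Y^\ell=g(X)$.

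Each such curve is geometrically a cyclic cover of the line of degree $\ell$, totally ramified over six points and unramified elsewhere. Its genus is $2(\ell-1)\ge2$, so it has finitely many $L$-points by Faltings' theorem [F]. Since the $x(nR)$ with $n\ge1$ are distinct, the lemma follows. ∎

**Proposition 11.** *Fix $S$, a prime $\mathfrak q$ of $K$, and an integer $k\ge1$. There are only finitely many pairs $(n,\ell)$ such that $\mathfrak B_n$ is an $\ell$-th power outside $S$ and $\operatorname{ord}_{\mathfrak q}\mathfrak B_n\ge\ell/k$. Moreover, $\ell$ is effectively bounded.*

*Proof.* Let $q$ be the residue characteristic of $\mathfrak q$, and take $a$ and $\ell_0$ from Theorem 3. If $q^a\mid n$, then $\ell\le\ell_0$.

Otherwise, since $\mathfrak q\mid\mathfrak B_n$, we can write $n=r(\mathfrak q)\,q^jn'$ with $j<a$ and $q\nmid n'$. By Lemma 4(i) and (ii),
$$\ell/k\le\operatorname{ord}_{\mathfrak q}\mathfrak B_n=\operatorname{ord}_{\mathfrak q}\mathfrak B_{r(\mathfrak q)q^j}\le\operatorname{ord}_{\mathfrak q}\mathfrak B_{r(\mathfrak q)q^a}.$$
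So $\ell$ is effectively bounded in both cases. Now apply Lemma 10 to each remaining $\ell$. ∎

*Proof of Theorem 2.* (a) Let $S$ be the set of prime factors of $\mathfrak c$, and let $m=r(\mathfrak c)$. Then $\mathfrak c\mid\mathfrak B_m$ and $\mathfrak c\ne\mathfrak B_m$, so we can fix a prime $\mathfrak q$ dividing $\mathfrak B_m\mathfrak c^{-1}$. If $\mathfrak B_n=\mathfrak c\,\mathfrak a^\ell$, then $m\mid n$, so $\mathfrak B_m\mid\mathfrak B_n$ and $\mathfrak q\mid\mathfrak a$. Thus $\operatorname{ord}_{\mathfrak q}\mathfrak B_n\ge\ell$, and Proposition 11 applies.

(b) Fix a prime $\mathfrak q\notin S$ dividing $\mathfrak B_m$. It divides $\mathfrak B_n$, so $\operatorname{ord}_{\mathfrak q}\mathfrak B_n\ge\ell$. Again Proposition 11 applies.

(c) Let $S$ be the set of prime factors of $\mathfrak B_1\cdots\mathfrak B_k$, and fix $\mathfrak q\in S$. A prime $\mathfrak p\notin S$ has $r(\mathfrak p)>k$, so it divides at most one of $k$ consecutive terms. Hence, if the product is an $\ell$-th power, each factor is an $\ell$-th power outside $S$.

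Since $r(\mathfrak q)\le k$, the prime $\mathfrak q$ divides the product, and so divides it at least $\ell$ times. Therefore $\operatorname{ord}_{\mathfrak q}\mathfrak B_{n+j}\ge\ell/k$ for some $0\le j<k$. Apply Proposition 11 to the pair $(n+j,\ell)$. ∎

Every perfect power is an $\ell$-th power for some prime $\ell$. So Theorem 2(b), with $K=\mathbb Q$, $m=1$ and $S=\emptyset$, proves Theorem 1.
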